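\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newcommand\CA{{\mathscr A}}
\newcommand\CM{{\mathcal M}}
\newcommand\CU{{\mathcal U}}
\newcommand\BBC{{\mathbb C}}
\newcommand\BBP{{\mathbb P}}
\newcommand\BBQ{{\mathbb Q}}
\newcommand\BBZ{{\mathbb Z}}
\newcommand\cd{\operatorname{cd}}
\newcommand\fl{\operatorname{fl}}
\newcommand\ol{\overline}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{condition}[equation]{Condition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title[Virtual fibrations of Coxeter arrangements]
{Virtual fibrations of Coxeter arrangements and the commensurability of Artin groups}
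\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Fadell, Neuwirth and Brieskorn proved the asphericity of the classical Coxeter
arrangements by fibering their complements repeatedly in punctured curves.
In 1999, Bestvina asked whether the resulting virtual poly-freeness extends to all
Artin groups of spherical type.

We settle this question for finitely generated free factors. A spherical Artin group
is virtually an iterated extension of finitely generated free groups if and only if
it has no component of type $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ or $H_4$.
The proof rests on a numerical obstruction which applies to all finite covers of an
affine surface at once. As an application, we complete the classification of
spherical Artin groups up to commensurability.
\end{abstract}

\maketitle

\section{Introduction and Results}

The complements of the Coxeter arrangements of types $A_n$, $B_n$, $D_n$ and $I_2(m)$
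are towers of locally trivial fibrations in punctured curves, by
Fadell--Neuwirth \cite{FN62} and Brieskorn \cite{Br73}. In type $D_n$ the first
projection is not linear. Amend and R\"ohrle \cite{AR19} analyze it by
compactifying the fibers and applying Thom's first isotopy lemma, the essential
point being that punctures must not collide. We use this principle in reverse.
In a fibration the boundary curves traced by the punctures are pairwise disjoint,
while the Euler characteristic prescribes how much of the boundary they make up.
In the exceptional types these requirements are incompatible on every finite cover.

\begin{defn}
A group is \emph{poly-free of length at most $k$} if it has a subnormal series with
$k$ factors, all free, of arbitrary rank. It is \emph{finitely poly-free} if it has
a finite subnormal series whose factors are finitely generated free groups.
\end{defn}

The towers above show that the corresponding Artin groups are virtually finitely
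poly-free. Deligne's theorem \cite{Del72} gives asphericity in all types, but no such
decomposition. Bestvina \cite{Bes99} asked whether every spherical Artin group is
virtually poly-free; see \cite{BMP19} for positive results on other Artin groups.
Our first main result decides the finitely generated form of this question.

\begin{theorem}
\label{thm:main}
For an Artin group $G$ of spherical type and rank $n$, the following are equivalent:
\begin{itemize}
\item[(i)] $G$ is virtually finitely poly-free;
\item[(ii)] $G$ is virtually poly-free of length at most $n$;
\item[(iii)] every irreducible component of $G$ is of type $A$, $B$, $D$ or $I_2(m)$.
\end{itemize}
\end{theorem}

Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.
Cumplido and Paris \cite{CP22} proved that two spherical Artin groups are commensurable
if and only if their irreducible components can be matched in commensurable pairs,
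and that the rank is an invariant. They also showed that the irreducible groups
commensurable with a braid group are exactly those of types $A_n$, $B_n$ and $I_2(m)$.
This left six pairs undecided. Soroko \cite{Sor21} separated $D_4$ from $F_4$ and
from $H_4$. To our knowledge the pairs
\begin{equation}
\label{eq:pairs}
(D_6,E_6),\qquad (D_7,E_7),\qquad (D_8,E_8),\qquad (F_4,H_4)
\end{equation}
have remained open. Our second main result finishes the classification.

\begin{theorem}
\label{thm:comm}
Two irreducible spherical Artin groups of different types are commensurable if and
only if both have rank $2$, or their types are $A_n$ and $B_n$ for some $n$.
\end{theorem}

Both theorems are reduced to statements about surfaces. Let $Y$ be a smooth complex
projective surface, $\Theta=\sum\Theta_i$ a simple normal crossing divisor and
$U=Y\setminus\Theta$. Write $\Theta_i^\circ$ for $\Theta_i$ minus the crossing points.

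\begin{condition}
\label{cond}
The surface $U$ is affine and aspherical, and $\chi(U)>0$. Every $\Theta_i$ meets
another component, and at each crossing point the two local meridians generate a
subgroup $\BBZ^2$ of $\pi_1(U)$.
\end{condition}

A \emph{virtual fibration} of $U$ is a surjection $\varphi\colon\Gamma\to F$, where
$\Gamma\le\pi_1(U)$ has finite index $d$ and both $F$ and $\ker\varphi$ are free.
Let $X\to U$ be the cover given by $\Gamma$, and $\pi\colon\ol X\to Y$ the
normalization of $Y$ in $X$. A component $D$ of $\pi^{-1}(\Theta)$ is
\emph{horizontal} if $\varphi$ kills its meridian, and \emph{vertical} otherwise.
With $r_D$ the ramification index of $\pi$ along $D$, put
\[
h_i=\frac1d\sum_{D\text{ horizontal over }\Theta_i} r_D\deg(D\to\Theta_i)\ \in[0,1].
\]

Suppose the $\Theta_i$ are partitioned into \emph{types} $I$, and put
$\Lambda_I=\sum_{i\in I}\Theta_i$. We require that $\Theta_i^2$,
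$\chi(\Theta_i^\circ)$ and all $\Theta_i\cdot\Lambda_J$ depend only on the type of
$\Theta_i$, and that some combination of the $\Lambda_J$ has positive square.
Put $e_I=-\sum_{i\in I}\Theta_i^2$. The \emph{density} $h_I$ is the mean of the $h_i$
with $i\in I$. Finally, a \emph{polygon} is a closed topological disc in $Y$ with
interior in $U$, whose boundary runs in $\Theta$ and changes component at each
crossing point it meets.

\begin{theorem}
\label{thm:test}
Assume Condition \ref{cond}, and let $\varphi$ be a virtual fibration of $U$.
\begin{itemize}
\item[(i)] There is a non-zero effective $\BBQ$-divisor $L$, supported on the
$\Theta_i$ with $h_i<1$, such that $L\cdot\Theta_i=-\chi(\Theta_i^\circ)h_i$ for
all $i$ and $L\cdot(K_Y+\Theta)=\chi(U)$.
\item[(ii)] If consecutive sides of a polygon lie on $\Theta_i$ and $\Theta_j$, then
$h_i+h_j\le1$. The sum of the $h_i$ over the sides of a pentagon is at most $2$.
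\item[(iii)] For every real combination $\Lambda=\sum x_I\Lambda_I$ of types with
$h_I>0$,
\[
Q(\Lambda):=\Lambda^2+\sum_I \frac{e_Ix_I^2}{h_I}\ \ge\ 0 .
\]
\end{itemize}
\end{theorem}

The degree $d$ does not occur in these constraints. Table \ref{table:surfaces} lists
the surfaces to which we apply them. All computations are done by hand.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|r|l|c}
\hline
arrangement & $\chi(U)$ & virtual fibrations & Lemma\\
\hline\hline
$H_3$ ($15$ lines) & 32 & none & \ref{lem:H3}\\
restriction of $E_6$ ($10$ lines) & 12 & none & \ref{lem:E6}\\
restriction of $F_4$ ($13$ lines) & 24 & densities are forced & \ref{lem:13}\\
elliptic $G_2$ ($6$ curves) & 30 & none & \ref{lem:G2}\\
restriction of $H_4$ ($31$ lines) & 180 & one density is positive & \ref{lem:31}\\
\hline
\end{tabular}
\smallskip
\caption{The surfaces used in Theorems \ref{thm:main} and \ref{thm:comm}.}
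\label{table:surfaces}
\end{table}

\begin{remark}
(i). Type $F_4$ is usually listed among the types fibered in \cite{Br73}.
Theorem \ref{thm:main} shows that it does not belong there. In
Remark \ref{rem:F4} we check directly that the map quoted for it is not a fibration.

(ii). We do not decide whether the exceptional groups are virtually poly-free when one
allows both factors of infinite rank and more than $n$ factors.

(iii). M\"ucksch \cite{Mu26} has shown that the asphericity claimed in \cite{AR19}
fails for some ideal subarrangements in type $D_n$. We take from \cite{AR19} only the
method; the one type $D_n$ fibration we use is Brieskorn's. Passing to a rank $3$
restriction in order to find an obstruction is also the strategy of \cite{Mu26}.
\end{remark}

Our references for root systems, arrangements and cohomological dimension are
\cite{Bou68}, \cite{OT92} and \cite{Bro82}.

\section{Preliminaries}

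\subsection{Poly-free groups}
Let $\fl(G)$ be the least number of infinite factors in a finite subnormal series of
$G$ whose factors are free or finite, and $\infty$ if there is no such series.
It does not increase on passing to a subgroup, and it is the same for commensurable
groups. We use freely that groups of cohomological dimension at most one, and
torsion-free virtually free groups, are free \cite{Sw69}.

\begin{lemma}
\label{lem:fl}
\begin{itemize}
\item[(i)] If $\fl(G\times\BBZ)\le k+1$, then $\fl(G)\le k$.
\item[(ii)] If $\fl(G)\le k+1$, then a subgroup of finite index in $G$ maps onto a
free group with a kernel $N$ satisfying $\fl(N)\le k$.
\item[(iii)] If $G$ is torsion-free and $\fl(G)\le2$, then $G$ is virtually
free-by-free and $\cd G\le2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i). Let $(G_j)$ be a descending series for $G\times\BBZ$, and let $i$ be the last
index with $G_i\cap\BBZ\ne1$. Then $G_i/G_{i+1}$ has infinite center, so it is
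infinite cyclic. Projecting the series to $G$ divides the $j$-th factor by the image
of $G_j\cap\BBZ$. For $j=i$ the quotient is finite. For $j\ne i$ the image is finite,
hence trivial if the factor is free.

(ii). Use the first infinite factor of the series, if there is one.

(iii). A torsion-free group with $\fl\le1$ is virtually free, hence free. Now use (ii)
and Serre's theorem \cite[VIII.3.1]{Bro82}.
\end{proof}

\subsection{Simplicial arrangements}
Let $\CA$ be an essential real simplicial arrangement, $\CM(\CA)$ its complexified
complement, $\CU(\CA)=\CM(\CA)/\BBC^*$ and $P(\CA)=\pi_1(\CM(\CA))$. Both spaces are
aspherical \cite{Del72}. Coxeter arrangements are simplicial, and so are all
restrictions $\CA^X$ of a simplicial arrangement.

A \emph{twist} about a flat $X$ is an element of $P(\CA)$ freely homotopic to a loop
$x_0+e^{i\theta}v$, with $x_0\in X$ generic and $v$ small and generic. Twists about
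hyperplanes are meridians. The twist $\zeta$ about the origin is central, and
$P(\CA)\cong\pi_1(\CU(\CA))\times\langle\zeta\rangle$.

The next lemma is known, cf.~\cite{Del72} and \cite{DH21}. We include a proof.

\begin{lemma}
\label{lem:embed}
\begin{itemize}
\item[(i)] If $X$ is a flat of dimension one, then
$P(\CA_X)\times\langle\zeta\rangle$ embeds in $P(\CA)$.
\item[(ii)] For $H\in\CA$, pushing off $H$ gives an embedding
$j\colon P(\CA^H)\times\BBZ\to P(\CA)$, which maps the generator of $\BBZ$ to a
meridian $m$ of $H$. If $\tau\in P(\CA^H)$ is a twist about $X$, then so is $j(\tau)m$.
\end{itemize}
\end{lemma}

\begin{proof}
(i). A small ball about a non-zero point of $X$ gives a map $P(\CA_X)\to P(\CA)$,
split by the inclusion $\CM(\CA)\subseteq\CM(\CA_X)$. The winding number about a
hyperplane not containing $X$ vanishes on its image, but not on $\zeta$.

(ii). Fix a real vector $v\notin H$. The map $j$ is induced by
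$(x,\theta)\mapsto x+\varepsilon(x)e^{i\theta}v$, with $\varepsilon>0$ continuous and
small. The claim about twists follows from this formula. The winding number about $H$
detects the factor $\BBZ$, so it remains to prove injectivity on $P(\CA^H)$.

For chambers $C,C'$ let $u(C,C')$ be the class of a path from $C$ to $C'$ through
points with imaginary part in $C$. Products of such classes are called positive.
By \cite[\S1]{Del72}, see also \cite{DDGKM}, every path class between chambers is
$fg^{-1}$ with $f,g$ positive. Moreover, each positive class has a unique normal form
$u(C_0,C_1)\cdots u(C_{k-1},C_k)$, in which consecutive chambers differ and every wall
of $C_i$ separating it from $C_{i+1}$ also separates it from $C_{i-1}$.

For a chamber $c$ of $\CA^H$ let $\hat c$ be the chamber of $\CA$ with facet $c$ on the
side of $v$. Then $j$ sends $u(c,c')$ to $u(\hat c,\hat c')$. Let $(c_i)$ be a normal
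sequence, and $K$ a wall of $\hat c_i$ separating it from $\hat c_{i+1}$. Then $K\ne H$,
and $K\cap H$ is a wall of $c_i$ because $\hat c_i$ is simplicial. It separates $c_i$
from $c_{i+1}$, hence from $c_{i-1}$. So $K$ separates $\hat c_i$ from $\hat c_{i-1}$.
Thus $j$ preserves normal forms, and $j(f)=j(g)$ forces $f=g$.
\end{proof}

\section{Proof of Theorem \ref{thm:test}}

We keep the notation of the introduction. Near each point of $\ol X$ the map $\pi$ is
an intermediate cover of a map of bidiscs $(u,v)\mapsto(u^k,v^l)$. Hence $\ol X$ has
only quotient singularities. They lie at the \emph{corners}, that is, the points over
crossing points of $\Theta$. Distinct components over the same $\Theta_i$ are disjoint.
Write $D^\circ$ for a boundary component $D$ minus its corners; this is an unramified
cover of some $\Theta_i^\circ$.

We first make $\varphi$ geometric. The comparison of Euler characteristics used here is
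classical, cf.~\cite{Suz77}. For its use in recognizing fibrations from the fundamental
group see \cite{Kot99} and \cite{Cat03}.

\begin{lemma}
\label{lem:geom}
There is a morphism $f\colon\ol X\to\ol C$ onto a smooth curve such that $C=f(X)$ is
affine with $\chi(C)<0$, and the following hold.
\begin{itemize}
\item[(i)] The map $\Gamma\to\pi_1(C)$ is onto and has the same kernel as $\varphi$.
\item[(ii)] The union of the vertical components is $f^{-1}(\ol C\setminus C)$.
\item[(iii)] The horizontal components $D$ are pairwise disjoint, and each
$D^\circ\to C$ is a finite unramified cover.
\item[(iv)] The general fiber $\Phi$ of $X\to C$ satisfies $\chi(X)=\chi(C)\chi(\Phi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $N=\ker\varphi$. As $\Gamma$ contains $\BBZ^2$, the group $F$ is not trivial.
If $F\cong\BBZ$, then $H_k(X;\BBQ(t))=H_k(N;\BBQ)\otimes_{\BBQ[t^{\pm1}]}\BBQ(t)$
vanishes for $k\ne1$, contrary to $\chi(X)>0$. So $F$ is non-abelian.

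Every character $\rho$ of $\Gamma$ pulled back from $F$ therefore has
$H^1(X;\BBC_\rho)\ne0$. By Arapura's theorem \cite[\S V.1]{Ara97}, see also \cite{DPS09},
a positive-dimensional component through $1$ of the locus of such characters is pulled
back by a surjective morphism $f\colon X\to C$, with connected general fiber $\Phi$,
onto a smooth curve with $\chi(C)<0$. Choose $f$ for a component containing all
characters of $F$. Call the points of $\ol C\setminus C$ punctures.

The map $f$ extends to $\ol X$. It suffices to check this on the bidiscs above, where
it is clear if $\ol C$ has positive genus. Otherwise there are three punctures. Their
fibers would pass through any point of indeterminacy and have no common component,
although they lie in the two coordinate axes.

By Thom's first isotopy lemma \cite{Th69}, the map $X\to C$ is a locally trivial
fibration over a cofinite subset $C_0\subseteq C$. So $f_*\colon\Gamma\to\pi_1(C)$ is
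onto, and the image $K$ of $\pi_1(\Phi)$ in $\Gamma$ is finitely generated and normal.
All characters of $F$ vanish on $\varphi(K)$, which thus has infinite index.
A finitely generated normal subgroup of infinite index in a free group is trivial.
Hence $\varphi(K)=1$, and $\varphi$ induces a map $\pi_1(C_0)\to F$. A positive power of
the loop about a point of $C\setminus C_0$ lifts to the boundary of a disc in $X$.
As $F$ is torsion-free, this loop is killed. Consequently
$K\subseteq\ker f_*\subseteq N$.

No corner maps to $C$, since its local group $\BBZ^2$ would lie in the free group $N$.
In particular $C$ is affine. Every boundary component contains a corner, so it either
dominates $\ol C$ or is contracted to a puncture. The fiber over a puncture is a union
of contracted boundary components. Therefore each corner lies on such a component, the
dominant components are pairwise disjoint, and each of them satisfies
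$D^\circ=D\cap f^{-1}(C)$.

The curve $\Phi$ is affine, so $K$ contains a boundary meridian and is non-trivial.
Thus $K$ has finite index in the free group $N$. The finite subgroup $N/\ker f_*$ of
$\pi_1(C)$ is trivial, which gives (i). The meridian of a contracted component maps to a
positive power of a loop about a puncture. So the horizontal components are exactly the
dominant ones, and (ii) follows.

Since $K$ is a free quotient of $\pi_1(\Phi)$, we have $\chi(\Phi)\le\chi(K)\le\chi(N)$.
By asphericity,
\[
\chi(X)=\chi(C)\chi(N)\le\chi(C)\chi(\Phi).
\]
On the other hand, the surface $f^{-1}(C)\subseteq\ol X$ is smooth, and it is proper
over $C$. Each of its fibers has Euler characteristic at least that of the general
fiber $\ol\Phi$, by \cite[III.11.4]{BHPV}. For horizontal $D$, the Riemann--Hurwitz
formula gives $\chi(D^\circ)\le\chi(C)\deg(D^\circ\to C)$, with equality only in the
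unramified case. Hence
\[
\chi(X)=\chi(f^{-1}(C))-\sum_D\chi(D^\circ)
\ge\chi(C)\Bigl(\chi(\ol\Phi)-\sum_D\deg(D^\circ\to C)\Bigr)=\chi(C)\chi(\Phi).
\]
Equality holds throughout, and this proves (iii) and (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:test}]
(i). Choose a puncture $\infty$, and put $L'=-\chi(C)f^*(\infty)$ and
$L=\frac1d\pi_*L'$. By Lemma \ref{lem:geom}, $L'$ is supported on vertical components,
and $L'\cdot D$ is $-\chi(D^\circ)$ for horizontal $D$ and $0$ for vertical $D$.
As $\pi^*\Theta_i=\sum r_DD$, the projection formula gives $L\cdot\Theta_i$.
The pullback of $K_Y+\Theta$ is $K_{\ol X}$ plus the reduced boundary, so it has degree
$-\chi(\Phi)$ on a fiber. Thus $d\,L\cdot(K_Y+\Theta)=\chi(C)\chi(\Phi)=d\,\chi(U)$.

(ii). The interior of a polygon has $d$ lifts to $X$. Since $\pi$ is finite, each
extends continuously to the closed disc. A side on $\Theta_i$ lands in a given
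component $D$ for exactly $r_D\deg(D\to\Theta_i)$ lifts, so it is horizontal for
exactly $dh_i$ lifts. No lift has two consecutive horizontal sides. In particular, a
lifted pentagon has at most two horizontal sides. Now sum over the lifts.

(iii). This is an analogue of Hoffman's bound for independent sets in a graph, with the
Hodge index theorem supplying the spectral information. Put
\[
Z=\sum_I\frac{x_I}{h_I}\ \sum_{D\text{ horizontal of type }I}r_DD .
\]
For $D$ over $\Theta_i$ we have
$(r_DD)^2=r_DD\cdot\pi^*\Theta_i=r_D\deg(D\to\Theta_i)\,\Theta_i^2$.
As the horizontal components are disjoint, $Z^2=-d\sum e_Ix_I^2/h_I$.
The projection formula and the definition of types give
$Z\cdot\pi^*\Lambda_J=d\,\Lambda\cdot\Lambda_J$ for every $J$. So $Z-\pi^*\Lambda$ is
orthogonal to $\pi^*\Lambda$ and to a class of positive square. The Hodge index theorem,
applied on a resolution of $\ol X$, yields
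\[
0\ge(Z-\pi^*\Lambda)^2=Z^2-d\Lambda^2=-d\,Q(\Lambda).\qedhere
\]
\end{proof}

\begin{example}
\label{ex:lines}
Let $U$ be the complement of a simplicial arrangement of $n$ lines in $\BBP^2$, with
intersection points $p$ of multiplicity $m_p$. Let $Y$ be the blow-up at the points
with $m_p\ge3$, and $\Theta$ the reduced total transform. Meridians of adjacent
components are independent in $H_1(U)$. So Condition \ref{cond} holds as soon as
$\chi(U)=3-2n+\sum(m_p-1)$ is positive. As types we take the orbits of a group of
symmetries.

Let $\mathsf H$ be the class of a general line and $\delta=L\cdot\mathsf H$.
We have $K_Y+\Theta=(n-3)\mathsf H-\sum(m_p-2)\mathsf E_p$, with $\mathsf E_p$ the
exceptional curves. Write $h_p$ for the density of the type of $\mathsf E_p$.
For a line $\ell$ of type $I$ with $k$ intersection points, Theorem \ref{thm:test}(i),
averaged over $I$, gives
\begin{equation}
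\label{eq:lines}
\delta=(k-2)h_I+\sum_{p\in\ell}(m_p-2)h_p,\qquad
(n-3)\delta-\sum_p(m_p-2)^2h_p=\chi(U).
\end{equation}
The closure of each real chamber in $Y$ is a polygon. It is a pentagon if exactly one
vertex of the chamber is a double point. By averaging, the inequalities of
Theorem \ref{thm:test}(ii) hold for the densities. From now on we denote a type and
its density by the same letter.
\end{example}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Types $H_3$ and $E_6$}

\begin{lemma}
\label{lem:H3}
For $\CA$ of type $H_3$, the surface $\CU(\CA)$ has no virtual fibration.
\end{lemma}

\begin{proof}
There are $15$ lines (type $a$), $10$ triple points (type $t$), $6$ quintuple points
(type $p$) and $15$ double points. Each line contains two points of each kind.
Given a virtual fibration, \eqref{eq:lines} reads $\delta=4a+2t+6p$ and
$12\delta-10t-54p=32$, so
\[
7(1-t)+9(1-p)=24a .
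\]
If $a=0$, then $t=p=1$ and $L$ is supported on the lines. But $\Lambda_a$ has degree
$-3+2=-1$ on each line, whereas $L\cdot\Lambda_a=60a=0$. So $a>0$.
By Theorem \ref{thm:test}(ii), $a\le\frac12$ and $t,p<1$.

We have $(e_a,e_t,e_p)=(45,10,6)$, $\Lambda_a^2=-15$ and
$\Lambda_a\Lambda_t=\Lambda_a\Lambda_p=30$. Hence
\[
0\le\frac1{15}\,Q\Bigl(\Lambda_a-\frac{3t}{1-t}\Lambda_t-\frac{5p}{1-p}\Lambda_p\Bigr)
=15+\frac3a-\frac6{1-t}-\frac{10}{1-p}.
\]
By the Cauchy--Schwarz inequality,
\[
24a\Bigl(\frac6{1-t}+\frac{10}{1-p}\Bigr)\ge(\sqrt{42}+\sqrt{90})^2>252 .
\]
Thus $15a+3>\frac{21}2$, contradicting $a\le\frac12$.
\end{proof}

In type $E_6$, number the simple roots as in \cite{Bou68}, and let $X$ be the flat
$\alpha_2=\alpha_3=\alpha_5=0$. By the list of positive roots, $\CA^X$ is defined by
\[
\alpha_4,\qquad \alpha_1+k\alpha_4,\qquad\alpha_6+k\alpha_4,\qquad
\alpha_1+\alpha_6+(k+1)\alpha_4\qquad(k=0,1,2).
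\]
Put $\alpha_4=1$, $x_1=\alpha_1+1$, $x_2=\alpha_6+1$ and $x_3=-x_1-x_2$. Then $\CA^X$
consists of the nine lines $x_i=0,\pm1$ and the line at infinity.

\begin{lemma}
\label{lem:E6}
The surface $\CU(\CA^X)$ has no virtual fibration.
\end{lemma}

\begin{proof}
The types are: the line at infinity ($a$), the six lines $x_i=\pm1$ ($b$), the three
lines $x_i=0$ ($c$), the three quadruple points at infinity ($q$), the six triple
points obtained by permuting $(1,-1,0)$ ($t$), and the origin ($z$). The six double
points are the permutations of $\pm(1,1,-2)$. Given a virtual fibration,
\eqref{eq:lines} reads
\[
\delta=a+6q=3b+2q+2t=2c+2q+2t+z,\qquad 7\delta-12q-6t-z=12 .
\]
The chambers $\{x_1,x_2<1<x_1+x_2\}$, $\{0<x_1<1<x_2\}$ and $\{x_1,x_2>1\}$ give
pentagons, and the types $c$ and $z$ are adjacent. So
\[
3b+2t\le2,\qquad 2b+c+q+t\le2,\qquad a+2b+2q\le2,\qquad c+z\le1 .
\]
The equations define an affine space of dimension $3$. The four points below lie in it,
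and the $i$-th point satisfies the $i$-th inequality strictly and the others with
equality. So the densities lie in their convex hull.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c}
(a,b,c,q,t,z)&\Psi=\frac{12}b+\frac9c+\frac{12}q+\frac6t+\frac9z\\ \hline
\frac1{17}(4,8,7,7,4,10)&117.3\\
\frac1{14}(4,6,4,6,5,10)&116.9\\
\frac15(-2,2,1,3,2,4)&121.25\\
\frac15(2,2,2,2,2,2)&120
\end{array}
\]
On this hull $b,c,q,t,z$ are positive and $\Psi$ is convex, so $\Psi\le121.25$. Now take
\[
\Lambda=\Lambda_b+\Lambda_c-2\Lambda_q-\Lambda_t-3\Lambda_z
\equiv9\mathsf H-5\Lambda_q-4\Lambda_t-6\Lambda_z .
\]
Then $\Lambda^2=81-75-96-36=-126$. Since $(e_b,e_c,e_q,e_t,e_z)=(12,9,3,6,1)$, we get
$Q(\Lambda)=\Psi-126<0$, a contradiction.
\end{proof}

\subsection{Two surfaces in type $F_4$}
In this subsection $\CA$ is of type $F_4$, with long hyperplanes $y_i=\pm y_j$ and short
hyperplanes $y_i=0$ and $y_1\pm y_2\pm y_3\pm y_4=0$.

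Let $H$ be a short hyperplane, say $y_4=0$. Then $\CA^H$ has three lines $y_i=0$
(type $a$), four lines $y_1\pm y_2\pm y_3=0$ (type $b$) and six lines $y_i=\pm y_j$
(type $c$). As flats of $\CA$ they have Coxeter types $B_2$, $A_2$ and $A_1\times A_1$.
The intersection points form four orbits under signed permutations: three quadruple
points such as $(1,0,0)$ (type $p$), six quadruple points such as $(1,1,0)$ (type $r$),
four triple points such as $(1,1,1)$ (type $t$), and twelve double points such as
$(2,1,1)$.

\begin{lemma}
\label{lem:13}
Every virtual fibration of $\CU(\CA^H)$ has $a=c=r=0$ and $b=p=t=1$.
\end{lemma}

\begin{proof}
Here \eqref{eq:lines} reads
\[
\delta=2a+4p+4r=4b+6r=4c+2p+2r+2t,\qquad10\delta-12p-24r-4t=24,
\]
which expresses $a,b,c,t$ in terms of $\delta,p,r$. The line $y_1=y_2+y_3$ cuts the
region $y_1>y_2>y_3>0$ into two chambers, both giving pentagons. Therefore
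\begin{align*}
a+b+c+p+r&=3-\tfrac14\delta\le2,\\
b+2c+r+t&=\tfrac34\delta-p-\tfrac32r\le2,\\
c+r&=3-\delta+p+\tfrac72r\le1.
\end{align*}
The first line gives $\delta\ge4$, and the sum of the other two gives $\delta\ge8r$.
Hence $b\ge1-\frac32r$ and $b\ge\frac12r$.

Suppose $r>0$. Then $a,b\le1-r<1$. We have $(e_a,e_b,e_r)=(9,8,6)$,
$\Lambda_a\Lambda_r=6$ and $\Lambda_b\Lambda_r=12$, and the seven lines of types $a$
and $b$ are disjoint in $Y$. Thus
\[
0\le\frac16\,Q\Bigl(\frac{2a}{3(1-a)}\Lambda_a+\frac{3b}{2(1-b)}\Lambda_b-\Lambda_r\Bigr)
=\frac{1-r}r-\frac{3b}{1-b}-\frac{2a}{3(1-a)} .
\]
If $r<\frac12$, then $\frac{3b}{1-b}\ge\frac{2-3r}r>\frac{1-r}r$, which is impossible.
If $r\ge\frac12$, then $\frac{3b}{1-b}\ge1\ge\frac{1-r}r$. This forces $r=\frac12$,
$b=\frac14$ and $a=0$, whence $\delta=4$, $p=\frac12$ and $t<0$, which is impossible too.

So $r=0$. Then $b=1$ and $\delta=4$, and the second pentagon gives $p=1$. The remaining
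values follow.
\end{proof}

For an elliptic curve $E=\BBC/\Omega$, the complement of the elliptic arrangement of type
$G_2$ is the affine surface
\[
V=\{(w_1,w_2,w_3)\in E^3\mid w_1+w_2+w_3=0,\ w_i\ne0,\ w_i\ne w_j\text{ for }i\ne j\}.
\]
Let $\lambda\colon\CU(\CA)\to\BBC\setminus\{0,1\}$ be the cross-ratio of
$y_1^2,\dots,y_4^2$. Its fibers lie in desmic quartic surfaces, and we use their
classical parametrization by elliptic functions.

\begin{lemma}
\label{lem:lambda}
The map $\lambda$ is a locally trivial fibration. Each component of a fiber is an
aspherical affine surface of Euler characteristic at least $30$, and has a finite
unramified cover in common with $V$.
\end{lemma}

\begin{proof}
Put $u_k=y_k^2$, and write $\prod(y_1\pm y_2\pm y_3\pm y_4)=R(u)$ with $R$ a quartic.
Then $\CU(\CA)$ is an eightfold unramified cover of
$U'=\{u\in\BBP^3\mid u_k\ne0,\ u_k\ne u_l,\ R(u)\ne0\}$, and it suffices to treat $U'$.

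View $u$ as the configuration $(u_1,\dots,u_4,0,\infty)$ on $\BBP^1$ up to M\"obius
transformations. Given the value of $\lambda$, we may move it to
$(\epsilon_1,\epsilon_2,\epsilon_3,\infty,\wp(\xi),\wp(\eta))$, where $\wp$ is the
Weierstrass function of a suitable lattice $\Omega$, with finite branch values
$\epsilon_k$. Here $2\xi,2\eta,\xi\pm\eta\notin\Omega$, and up to signs
\[
y=\Bigl(\frac{f_1(\xi)}{f_1(\eta)}:\frac{f_2(\xi)}{f_2(\eta)}:
\frac{f_3(\xi)}{f_3(\eta)}:1\Bigr),\qquad f_k=\sqrt{\wp-\epsilon_k}.
\]
The $f_k$ are odd meromorphic functions, and $\Omega/2\Omega$ acts on them by the four
even sign changes. For fixed $\eta$ this formula embeds $\BBC/2\Omega$ as a quartic
curve whose plane sections have sum zero. It maps $\eta+\Omega$ to the four sign
vectors $(\pm1:\pm1:\pm1:1)$ with an even number of minus signs, and $-\eta+\Omega$ to
the four others. Each plane $y_1\pm y_2\pm y_3\pm y_4=0$ contains three sign vectors,
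all of the same parity. Its fourth intersection with the curve therefore lies in
$\pm3\eta+\Omega$. So $R(u)\ne0$ amounts to $\xi\pm3\eta\notin\Omega$.

The fiber of $U'$ is thus the quotient of
\[
V'=\{(\xi,\eta)\in E^2\mid2\xi,\ 2\eta,\ \xi\pm\eta,\ \xi\pm3\eta\ne0\}
\]
by the free action of $\{\pm1\}^2$. Real linear identifications of nearby lattices
trivialize this family. The fibers have aspherical components, since the base and the
total space are aspherical. Finally,
$(\xi,\eta)\mapsto(\eta+\xi,\eta-\xi,-2\eta)$ is an unramified cover $V'\to V$ of
degree $4$. So the fiber of $U'$ has Euler characteristic $\chi(V)$. The six elliptic
curves removed to obtain $V$ all meet at the origin, and otherwise in eight triple
points $(w,w,w)$ with $3w=0$ and in nine double points. Hence $\chi(V)=5+16+9=30$.
\end{proof}

\begin{lemma}
\label{lem:G2}
The surface $V$ has no virtual fibration.
\end{lemma}

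\begin{proof}
Let $Y$ be the blow-up of the abelian surface $\{\sum w_i=0\}$ at the origin (type $z$)
and at the eight triple points (type $t$). The three curves $w_i=0$ (type $a$) have
square $-1$ and $4$ crossing points each. The three curves $w_i=w_j$ (type $b$) have
square $-9$ and $12$ crossing points each. Curves of the same type are disjoint, and
\[
\Lambda_a\Lambda_b=9,\qquad\Lambda_a\Lambda_z=\Lambda_b\Lambda_z=3,\qquad
\Lambda_a\Lambda_t=0,\qquad\Lambda_b\Lambda_t=24 .
\]
The orders of the three units $\wp(w_i)-\wp(w_j)$ along components of types $a,b,t,z$
are permutations of $(1,-2,-2)$, $(1,0,0)$, $(1,1,1)$, $(-2,-2,-2)$. So adjacent
meridians are independent in homology. With Lemma \ref{lem:lambda}, this gives
Condition \ref{cond}.

We have $K_Y+\Theta=\Lambda_a+\Lambda_b+2\Lambda_z+2\Lambda_t$. The identity
$\sum_{i<j}(w_i-w_j)^2=3\sum w_i^2$ of quadratic forms on $\{\sum w_i=0\}$ gives the
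numerical equivalence $\Lambda_b+3\Lambda_z+3\Lambda_t\equiv3(\Lambda_a+3\Lambda_z)$.
For a virtual fibration, Theorem \ref{thm:test}(i) therefore yields
\[
12a+36b+8z+16t=30,\qquad3b+2t=3a+2z .
\]
For primitive $\omega\in\Omega$, the triangle with vertices $0$,
$(\frac13,\frac13,-\frac23)\omega$ and $(\frac12,0,-\frac12)\omega$ gives a pentagon
with sides of types $a,z,b,t,b$. Average over the permutations of the coordinates and
over one $\omega$ for each triple point. We obtain $a+b\le1$ and $a+2b+z+t\le2$.
By the two equations, $2(a+2b+z+t)=5-a-b$. Hence
\[
a+b=1,\qquad z=\tfrac34-a,\qquad t=2a-\tfrac34,\qquad\tfrac38\le a\le\tfrac34 .
\]
For $\Lambda=3a\Lambda_a-b\Lambda_b$ we get $Q(\Lambda)=-27(a+b)^2+27(a+b)=0$.
Both $\Lambda\cdot\Lambda_z=12a-3$ and $\Lambda\cdot\Lambda_t=-24b$ are non-zero, and at
least one of $z,t$ is positive. Adding to $\Lambda$ a small multiple of the
corresponding class, with the appropriate sign, makes $Q$ negative. This is a
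contradiction.
\end{proof}

\subsection{Free quotients in rank four}
Let $G=\langle s_1,s_2,s_3,s_4\rangle$ be the Artin group of type $F_4$ or $H_4$,
numbered along the diagram, and $P=P(\CA)$ its pure subgroup. In type $F_4$, the
generators $s_3$ and $s_4$ are the short ones.

Call a surjection $\varphi\colon\Gamma\to F$ \emph{admissible} if $\Gamma\le P$ is normal
of finite index $k$ in $G$, the group $F$ is free and non-abelian, and
$\cd(\ker\varphi)\le3$. The $G$-conjugates of $\varphi$ are then admissible too.
An element $g\in G$ is \emph{horizontal} if $\varphi(g^k)=1$, and \emph{vertical}
otherwise. Any element centralizing a subgroup of $\Gamma$ with non-abelian image is
horizontal. In particular $\zeta$ is horizontal. By Lemma \ref{lem:lambda}, in type
$F_4$ the map $\lambda_*$ restricts to an admissible map on every such $\Gamma$.

\begin{lemma}
\label{lem:adm}
Let $\varphi$ be admissible.
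\begin{itemize}
\item[(i)] Take a union of conjugacy classes of $G$ consisting of vertical elements, and
join two of its elements if they commute. If $\Sigma\le G$ stabilizes a component of this
graph, then $\varphi(\Sigma\cap\Gamma)$ is cyclic.
\item[(ii)] Some conjugate of some $s_i$ is horizontal.
\item[(iii)] If $G_1\times\BBZ^2\le P$ and $\BBZ^2$ is generated by horizontal elements,
then $G_1\cap\ker\varphi$ is free.
\item[(iv)] If the meridian $m$ in Lemma \ref{lem:embed}(ii) is horizontal, then
$\varphi\circ j$ induces a virtual fibration of $\CU(\CA^H)$. The boundary component
determined by a twist $\tau$ is horizontal if and only if $j(\tau)m$ is.
\end{itemize}
\end{lemma}

\begin{proof}
(i). The elements $\varphi(g^k)$, for $g$ in the component, lie in a single maximal cyclic
subgroup of $F$. This subgroup is normalized by $\varphi(\Sigma\cap\Gamma)$, and it is its
own normalizer.

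(ii). Otherwise apply (i) to the conjugates of the generators. As $s_2,s_4,s_1,s_3$ is a
path, its component is stable under $G$. So $F$ would be cyclic.

(iii). The kernel of $\varphi$ contains a copy of $(G_1\cap\ker\varphi)\times\BBZ^2$, so
$\cd(G_1\cap\ker\varphi)\le1$.

(iv). The image of $j$ is isomorphic to $\pi_1(\CU(\CA^H))\times\langle m,\zeta\rangle$.
Apply (iii), and note that the boundary meridians of $\CU(\CA^H)$ are the images of the
twists about its lines and multiple points.
\end{proof}

\begin{lemma}
\label{lem:unique}
Let $\varphi$ be admissible in type $F_4$. Possibly after applying the diagram
automorphism, $\ker\varphi$ contains $\Gamma\cap\ker\lambda_*$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:adm}(ii) we may assume that some conjugate of $s_4$ is horizontal.

Suppose first that $s_4$ itself is horizontal. Let $H$ be its wall, so that $m=s_4^2$, and
let $X\subset H$ be the flat of $\{s_3,s_4\}$. In $\CA^H$ this is a line of type $b$, and
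$b=1$ by Lemmas \ref{lem:adm}(iv) and \ref{lem:13}. Push the loops of $\CM(\CA^X)$ off $X$
into $H$, and then off $H$. They form a subgroup $G_1\le P$ which commutes with $s_3^2$,
because near $\CM(\CA^X)$ the complement is the product of $\CM(\CA^X)$ with the
transversal complement. By Lemma \ref{lem:geom}(i) and (iii), $\varphi(G_1\cap\Gamma)$ is
non-abelian. So $s_3$ is horizontal.

The same applies to all conjugates of $\varphi$. Hence the non-empty set of $g\in G$ with
$gs_4g^{-1}$ horizontal is stable under right multiplication by $(s_4s_3s_4)^{\pm1}$.
It is also stable under the centralizer of $s_4$, which contains $s_1,s_2,s_4$. So it is all
of $G$.

We can now use $a=c=0$ from Lemma \ref{lem:13} for every conjugate of $\varphi$. It shows
that all conjugates of the twists $(s_2s_3)^4$ and $s_2^2s_4^2$ are vertical, and hence so
are all conjugates of $s_2$. Apply Lemma \ref{lem:adm}(i) to the classes of $s_2$ and
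$(s_2s_3)^4$, with $\Sigma$ the stabilizer of the component containing these two commuting
elements. Then $\Sigma$ contains both centralizers, so it contains $s_2$, $s_4$ and
\[
t_1=s_3,\qquad t_2=s_2t_1s_2^{-1},\qquad t_3=s_1t_2s_1^{-1}.
\]
Indeed, $t_3$ commutes with $s_2=(s_1s_2)s_1(s_1s_2)^{-1}$. The braid relations also show
that $s_2$ commutes with $t_1t_2$ and, after conjugation by $s_2s_1$, that $s_1$ commutes
with $t_2t_3$. Thus $\langle s_1,s_2\rangle$ normalizes
$N=\langle t_1,t_2,t_3,s_4\rangle$, which is therefore the normal closure of
$\{s_3,s_4\}$ in $G$. The group $\varphi(N\cap\Gamma)$ is cyclic and normal in $F$, hence
trivial.

Now $G/N$ is the braid group on three strands, and $F$ has trivial center. So $\varphi$
factors through the image $\Gamma'$ of $\Gamma$ in the central quotient
$\mathrm{PSL}_2(\BBZ)$ of $G/N$. The same holds for $\lambda_*$, for which $s_4$ is
horizontal because $\lambda$ extends over the generic points of the short hyperplanes.
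By Lemma \ref{lem:lambda}, the image of $\Gamma\cap\ker\lambda_*$ in the virtually free
group $\Gamma'$ is finitely generated, normal and of infinite index. So it is finite, and
$\varphi$ kills it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The fibrations of \cite{FN62} and \cite{Br73}, see also \cite[\S5]{FR85}, show that (iii)
implies (i). A finitely poly-free group with $k$ non-trivial factors is a duality group of
dimension $k$, by the extension theorem of \cite{BE73}. Since $\CM(\CA)$ is an aspherical
affine variety of dimension $n$, this shows that (i) implies (ii).

Assume (ii), so that $\fl(P(\CA))\le\operatorname{rank}\CA$ for the Coxeter arrangement
$\CA$. By Lemmas \ref{lem:embed} and \ref{lem:fl}(i), this inequality passes to parabolic
subarrangements and to restrictions. If (iii) fails, we may thus assume that $\CA$ has type
$H_3$, $E_6$ or $F_4$. In rank $3$ the inequality provides a virtual fibration of the
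projective complement, by Lemma \ref{lem:fl}. So Lemmas \ref{lem:H3} and \ref{lem:E6} exclude
$H_3$ and $E_6$.

In type $F_4$, Lemma \ref{lem:fl} gives a subgroup $\Gamma_0\le\pi_1(\CU(\CA))$ of finite
index and a surjection $\varphi\colon\Gamma_0\to F$ onto a free group, whose kernel has
$\fl\le2$ and $\cd\le2$. Suppose $F$ is cyclic. Let $\Gamma_0$ act on $\BBQ(t)$ through an
embedding $F\le\langle t\rangle$. Then $H_3(\Gamma_0;\BBQ(t))=0$, since
$H_3(\ker\varphi;\BBQ)=0$. But by Lemma \ref{lem:lambda}, $K_0=\Gamma_0\cap\ker\lambda_*$ has
a finite $2$-dimensional classifying space with $\chi>1$, so $H_2(K_0;\BBQ(t))\ne0$. As
$\Gamma_0/K_0$ is free of rank at least $2$,
\[
H_3(\Gamma_0;\BBQ(t))=H_1\bigl(\Gamma_0/K_0;H_2(K_0;\BBQ(t))\bigr)\ne0 .
\]
This contradiction shows that $F$ is non-abelian.

Pull $\varphi$ back to $P$ and restrict it to the normal core in $G$. This gives an admissible
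map whose kernel has $\fl\le3$. By Lemma \ref{lem:unique}, the kernel of $\lambda_*$ on $P$
also has $\fl\le3$. That kernel is commensurable with $\pi_1(V)\times\BBZ$. So $V$ has a
virtual fibration by Lemma \ref{lem:fl}, contradicting Lemma \ref{lem:G2}.
\end{proof}

\begin{remark}
\label{rem:F4}
The map quoted from \cite{Br73} for type $F_4$, cf.~\cite[\S2.1]{CFR}, has coordinates
$y_1y_2y_3y_4(y_4^2-y_i^2)$ for $i=1,2,3$. Each of its fibers is a $48$-fold unramified cover
of the intersection of $U'$ with a line through $(1:1:1:1)$. This is a triple point of the
quartic $R=0$, so a general such line has six punctures: the triple point, the four points
$u_k=0$, and one further zero of $R$. On the line through $(1:4:9:0)$ that zero coincides
with the point $u_4=0$, because $1+2-3=0$. So the Euler characteristic of the fiber jumps
from $-192$ to $-144$. The asphericity of the arrangement is unaffected, by \cite{Del72}.
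\end{remark}

\section{Proof of Theorem \ref{thm:comm}}

Theorem \ref{thm:main} does not distinguish $F_4$ from $H_4$. We show that in type $H_4$ there
is not even an analogue of the map $\lambda$.

Let $\CA$ be of type $H_4$ and $H\in\CA$. The arrangement $\CA$ has $60$ hyperplanes. It has
$450$, $200$, $72$ flats of types $A_1\times A_1$, $A_2$, $I_2(5)$, and $60$, $300$, $600$,
$360$ flats of types $H_3$, $A_3$, $A_1\times A_2$, $A_1\times I_2(5)$, see
\cite[App.~C]{OT92}. So $\CA^H$ has $15$, $10$ and $6$ lines of the three respective kinds,
which we call types $a$, $b$ and $c$. Its intersection points are as follows, where we
underline the factor containing $H$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccccc}
\text{flat}&H_3&A_3&\underline{A_1}\times A_2&\underline{A_1}\times I_2(5)&
A_1\times\underline{A_2}&A_1\times\underline{I_2(5)}\\ \hline
\text{number}&15&30&10&6&30&30\\
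\text{lines}&a^2b^2c^2&ab^2&a^3&a^5&ab&ac\\
\text{type}&q&t&t'&p&&
\end{array}
\]
Each column is an orbit of the stabilizer of $H$ in the Coxeter group.

\begin{lemma}
\label{lem:31}
The surface $\CU(\CA^H)$ has no virtual fibration with $q=0$.
\end{lemma}

\begin{proof}
A line of type $a$ contains two points of each of the types $q,t,t',p$ and four double
points. A line of type $c$ contains five points of type $q$ and five double points.
For $q=0$, equations \eqref{eq:lines} give $\delta=10a+2t+2t'+6p=8c$ and
\[
180=28\delta-30t-10t'-54p=19\delta+90a-12t+8t'\le152c+90a+8 .
\]
Since $a+c\le1$, the right side is at most $160$.
\end{proof}

\begin{lemma}
\label{lem:H4}
There is no admissible map in type $H_4$.
\end{lemma}

\begin{proof}
Let $\varphi$ be admissible, and let $\sigma$ be a twist about a flat $X$ of type $H_3$. By
Lemma \ref{lem:embed}(i), $P$ contains $G_1\times\langle\sigma,\zeta\rangle$, with $G_1$ the
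fundamental group of the projective complement of type $H_3$. So $\sigma$ is vertical, by
Lemmas \ref{lem:adm}(iii) and \ref{lem:H3}. This holds for every such twist.

By Lemma \ref{lem:adm}(ii), after conjugating $\varphi$ some meridian $m=s_i^2$ is horizontal.
Lemma \ref{lem:adm}(iv) then gives a virtual fibration of $\CU(\CA^H)$ with $q=0$,
contradicting Lemma \ref{lem:31}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comm}]
By the results of \cite{CP22} and \cite{Sor21} recalled in the introduction, we have to separate
the four pairs in \eqref{eq:pairs}. Being virtually finitely poly-free is a commensurability
invariant, so Theorem \ref{thm:main} separates $D_n$ from $E_n$ for $n=6,7,8$.

Another commensurability invariant is the existence of a subgroup of finite index that maps onto
a non-abelian free group with kernel of cohomological dimension at most $3$. Such a subgroup
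exists in type $F_4$, by Lemma \ref{lem:lambda}. In type $H_4$ it would give an admissible map by
restriction, which Lemma \ref{lem:H4} rules out.
\end{proof}

\end{document}
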